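\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\proof}{{\bf Proof:  }}
\newcommand{\example}{{\bf Example:  }}
\newcommand{\hb}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cN}{{\cal N}}
\newcommand{\vol}{{\rm vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\parindent0pt

\title{\bf Localization of invariant distributions\\ on quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}



\maketitle

\begin{abstract} Generic orbital integrals are shown to be dense in the invariant distributions on any representation
of a split reductive group over a non-archimedean local field which satisfies a weight inequality. For half-densities,
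this applies to the simple representations of every quiver. As a consequence, lattice counts in simple representations
are shown to span the twisted traces on the Hall algebra.
\end{abstract}

\section{Introduction}\label{introduction}

A moduli space retains only the well-behaved orbits of a group action. The moduli of simple representations of a quiver,
for instance, omit the whole nullcone, whose classification is usually a wild problem. It is therefore natural to ask how
much of the action can be recovered from the moduli space.\\[2ex]
Over a local field, this question has a classical precise form. Integration along a generic orbit defines an invariant
distribution. The action is said to satisfy the density principle if these orbital integrals span a weakly dense subspace
of all invariant distributions, including those supported on the nullcone. Equivalently, the Schwartz space of the
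quotient stack (see \cite{BK}) embeds into a space of functions on the generic orbits.\\[2ex]
Harish-Chandra \cite{HC} proved this principle for adjoint representations in characteristic zero, and thus for the quiver
with a single loop. Xue \cite{X} proved a twisted version for a symmetric space whose tangent space belongs to the oriented
cycle of length two, and Zhang \cite{Z} treated the action underlying the Jacquet--Rallis trace formula in small rank.
On the other hand, Rader and Rallis \cite{RR} found that the principle fails for certain symmetric spaces. The proofs
just mentioned rest on an explicit knowledge of the nilpotent orbits. No such knowledge is available even for pairs of
matrices up to simultaneous conjugation.\\[2ex]
The first main result of this paper, Theorem \ref{density}, establishes the density principle for every representation of
a split reductive group whose weights outweigh the roots, over every non-archimedean local field. It comes with an explicit
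formula recovering a function, modulo the obvious relations, from its orbital integrals. By Theorem \ref{quivers}, the
hypothesis holds for half-densities on every quiver and in every dimension in which simple representations exist. It also
holds for all anisotropic dimension vectors in the fundamental region, so quivers without oriented cycles are covered as
well. These results are formulated in section \ref{orbital}.\\[2ex]
The proof does not look at the nullcone at all. It is a localization argument in the spirit of \cite{R}, where the Euler
characteristic of projectivized moduli of simple representations is computed by discarding all non-trivial torus orbits.
Here the gradings of \cite{R} are replaced by filtrations by lattices, that is, by points of the Bruhat--Tits building.
In section \ref{cancellation}, we cut the building into a base point and pieces of Euler characteristic zero, along which
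certain truncations of a given function are constant. In section \ref{inversion}, we regroup the resulting alternating sum
into orbits of cells, and it turns into an integral of orbital integrals.\\[1ex]
Alternating sums of idempotents over the building go back to Schneider and Stuhler \cite{SS} and to Meyer and Solleveld
\cite{MS}. Our model is the formula of Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV} for the Bernstein projectors, which
they also apply to invariant distributions on the group. Their idempotents average over compact subgroups. Ours come
from the linear structure of the representation, and combine an average with a cut-off. The convergence condition we use is
integrability of matrix coefficients, as in \cite{Li}.\\[2ex]
In \cite[Section 6]{R}, the Euler characteristic is expressed through the $0$-th Hochschild homology of the path algebra,
and a relation between the moduli of simple representations and convolution algebras is suggested. Our second main result,
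Theorem \ref{traces}, proved in section \ref{hall}, gives one such relation. Counting lattices in a simple representation
over the local field defines a twisted trace on the Hall algebra over the residue field, and these counts span all twisted
traces of the given degree. For a single matrix, the connection between lattice counts and the Hall algebra is due to
Waldspurger \cite{Wa}; see also \cite{KT}.

\section{Orbital integrals on quiver moduli}\label{orbital}

Let $K$ be a non-archimedean local field of any characteristic, with valuation $v$, ring of integers $\cO$, uniformizer
$\varpi$ and residue field $k$ of cardinality $q$. Let $G$ be the group of $K$-points of a split connected reductive group,
with split maximal torus $T$, set of roots $\Phi$ and Weyl group $W$. We fix a split model over $\cO$, and normalize the Haar
measure on $G$ by $\vol(G(\cO))=1$.\\[1ex]
Let $V$ be a finite dimensional rational representation over $K$. We denote by $\Omega$ the family of its weights, repeated
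according to their multiplicities, and by $\cS(V)$ the space of locally constant, compactly supported functions
$V\rightarrow{\bf C}$. A continuous character $\chi:G\rightarrow{\bf C}^*$ defines a right action of $G$ on $\cS(V)$ by
$$(f|g)(x)=\chi(g)f(gx).$$
Let $\cN\subset\cS(V)$ be the span of all functions $f|g-f$. A $\chi$-invariant distribution is a linear form on $\cS(V)$
vanishing on $\cN$. The basic examples are the orbital integrals
$$f\mapsto Jf(x)=\int_Gf(gx)\chi(g)\,dg,$$
for those $x\in V$ at which they converge absolutely for all $f$.\\[1ex]
Define a linear form $\theta$ on $\cA=X_*(T)\otimes{\bf R}$ by
$|\chi(\lambda(\varpi))|=q^{-\theta(\lambda)}$ for $\lambda\in X_*(T)$, and write $t^+=\max(t,0)$.

\begin{definition} The pair $(V,\chi)$ is called integrable if
\begin{equation}\theta(\lambda)+\sum_{\alpha\in\Phi}\alpha(\lambda)^+<\sum_{w\in\Omega}w(\lambda)^+\label{weights}
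\end{equation}
for all non-zero $\lambda\in\cA$.
\end{definition}

For example, the sum of $m\geq 2$ copies of the adjoint representation of a semisimple group is integrable for $\chi=1$.

\begin{theorem}\label{density} Assume that $(V,\chi)$ is integrable. Then the orbital integrals converge absolutely at
almost all points of $V$, and a function $f\in\cS(V)$ belongs to $\cN$ if and only if $Jf$ vanishes almost everywhere.
\end{theorem}

Thus the orbital integrals at the points of any set of full measure, on which they converge, have common kernel $\cN$. This
means that they span a weakly dense subspace of the $\chi$-invariant distributions.\\[2ex]
Now let $Q$ be a finite quiver with set of vertices $Q_0$; loops and oriented cycles are allowed. Its Euler form and the
symmetrization are
$$\langle d,e\rangle=\sum_{i\in Q_0}d_ie_i-\sum_{a:i\rightarrow j}d_ie_j,\qquad (d,e)=\langle d,e\rangle+\langle e,d\rangle.$$
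For a non-zero dimension vector $d\in{\bf N}Q_0$, we consider the base change action of
$$G=\Big(\prod_{i\in Q_0}{\rm GL}_{d_i}(K)\Big)/K^*\quad\mbox{ on }\quad
V=R_d(K)=\bigoplus_{a:i\rightarrow j}{\rm Hom}(K^{d_i},K^{d_j}).$$
Each real linear form $\theta(e)=\sum_i\theta_ie_i$ with $\theta(d)=0$ defines a character
$$\chi_\theta(g)=\prod_{i\in Q_0}|\det g_i|^{\theta_i}$$
of $G$. There is a distinguished choice, namely
$$\theta_0(e)=\frac{1}{2}\big(\langle e,d\rangle-\langle d,e\rangle\big).$$
The character $\chi_{\theta_0}$ is the square root of the absolute value of the determinant of the action on $R_d(K)$, so it
describes the natural action on half-densities. It is trivial if $Q$ is symmetric, that is, if its Euler form is symmetric.\\[1ex]
Recall that $d$ belongs to the fundamental region if it has connected support and $(d,i)\leq 0$ for all $i\in Q_0$. We write
$0<e<d$ if $e$ and $d-e$ are both non-zero dimension vectors. A representation over $K$ will be called simple if it is
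absolutely simple. If simple representations of dimension vector $d$ exist, they form a non-empty Zariski open subset of
$R_d(K)$, whose complement has measure zero.

\begin{theorem}\label{quivers} Let $\chi$ be the product of $\chi_\theta$ and a unitary character. The density principle of
Theorem \ref{density} holds for $(R_d(K),\chi)$ provided that
\begin{equation}\langle e,d-e\rangle<\theta(e)\quad\mbox{ for all }0<e<d.\label{euler}\end{equation}
This inequality is satisfied for $\theta=\theta_0$ in each of the following cases:
\begin{itemize}
\item there exists a simple representation of dimension vector $d$,
\item $d$ belongs to the fundamental region, and $\langle d,d\rangle<0$ or $d$ is indivisible.
\end{itemize}
\end{theorem}

In particular, let $m\geq 2$. Every distribution on $m$-tuples of $n\times n$-matrices which is invariant under simultaneous
conjugation is a weak limit of linear combinations of orbital integrals of simple tuples.\\[2ex]
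To formulate the application, let $H_d$ be the space of complex functions on the set of isomorphism classes of representations
of $Q$ over $k$ of dimension vector $d$. The Hall algebra is $H=\bigoplus_dH_d$, with product
$$(h*h')(Y)=\sum_{U\subset Y}h(U)h'(Y/U),$$
the sum running over all subrepresentations. We call a linear form $\tau$ on $H_d$ a $\theta$-trace if
$$\tau(h*h')=q^{\theta(e)}\tau(h'*h)\quad\mbox{ for all }0<e<d,\ h\in H_e,\ h'\in H_{d-e}.$$
For $\theta=0$, these forms constitute the dual of ${\rm HH}_0(H)_d=(H/[H,H])_d$.\\[1ex]
A lattice is a tuple $\Lambda=(\Lambda_i)_i$ of $\cO$-lattices $\Lambda_i\subset K^{d_i}$. We put
$|\Lambda|^\theta=\prod_i\vol(\Lambda_i)^{\theta_i}$, where $\vol(\cO^{d_i})=1$. This number is not changed by rescaling $\Lambda$.
If $\Lambda$ is preserved by $X\in R_d(K)$, then $\Lambda/\varpi\Lambda$ is a representation over $k$. For simple $X$, we
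define the lattice count
$$\tau_X(h)=\sum_\Lambda|\Lambda|^{-\theta}\,h(\Lambda/\varpi\Lambda)\qquad(h\in H_d),$$
where $\Lambda$ runs over the lattices preserved by $X$, up to rescaling. The sum is finite by Lemma \ref{finite} below.

\begin{theorem}\label{traces} Assume that simple representations of dimension vector $d$ exist, and that $\theta$ satisfies
(\ref{euler}), for example $\theta=\theta_0$. Then the lattice counts $\tau_X$ of the simple representations $X\in R_d(K)$
span the space of $\theta$-traces on $H_d$.
\end{theorem}

\section{Cancellation on the building}\label{cancellation}

In this section and the next, $G$, $V$ and $\chi$ are arbitrary. Let $\cB$ be the extended Bruhat--Tits building of $G$. It
contains $\cA$ as an apartment, whose origin is denoted by $o$. Let $N\subset G$ be the normalizer of $T$, and let
$u_\alpha:K\rightarrow G$ be the root homomorphisms of the split model. We use the following standard facts
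(see \cite[7.4]{BT}, \cite[Sections 1--3]{Ti}):
\begin{itemize}
\item The group $N=T(K)N(\cO)$ preserves $\cA$. Here $N(\cO)$ acts through $W$, and $t\in T(K)$ acts by the translation
given by $\psi(tp)=\psi(p)-v(\psi(t))$ for all characters $\psi$ of $T$.
\item Stabilizers of points of $\cB$ are compact and open. The group $G(\cO)$ fixes $o$, and $\cB=G(\cO)\cA$.
\item The element $u_\alpha(c)$ fixes all $p\in\cA$ with $v(c)+\alpha(p)\geq 0$.
\item For a non-empty subset $Z\subset\cA$, let $U_Z$ be the group generated by those $u_\alpha(c)$ for which
$v(c)+\alpha\geq 0$ on $Z$. Then
\begin{equation}gZ\subset\cA\quad\mbox{ implies }\quad g\in NU_Z.\label{fixer}\end{equation}
\end{itemize}

Choose a finite $W$-stable set $\Psi$ of non-zero characters of $T$ which spans $\cA^*$ and contains the roots and the non-zero
weights of $V$. The hyperplanes $\psi=j$, for $\psi\in\Psi$ and $j\in{\bf Z}$, cut $\cA$ into bounded, relatively open convex
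polytopes, which are permuted by $N$. These polytopes and their $G$-translates are called cells. The point $o$ is a cell.

\begin{lemma}\label{cells} The cells form a partition of $\cB$. They fall into finitely many $G$-orbits, and the stabilizer
$G_\sigma$ of any cell $\sigma$ is compact and open.
\end{lemma}

\proof Let $\sigma\subset\cA$ be a cell, and assume that $gp\in\cA$ for some $p\in\sigma$. Since $\Psi$ contains the roots,
$U_{\{p\}}$ fixes $\sigma$ pointwise. By (\ref{fixer}), $g$ agrees on $\sigma$ with an element of $N$. Thus $g\sigma$ is one of the
polytopes in $\cA$, which proves the first claim. The same argument identifies $G_\sigma$ with the stabilizer of the barycentre of
$\sigma$. Finally, the translations by $X_*(T)$ have only finitely many orbits on the cells in $\cA$.\hb

We now define a coarser partition, which depends on the base point $o$. Let $\nu:{\bf R}\rightarrow{\bf Z}$ be rounding away
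from zero, that is,
$$\nu(t)=\lceil t\rceil\mbox{ for }t\geq 0,\qquad\nu(t)=\lfloor t\rfloor\mbox{ for }t\leq 0.$$
The non-empty fibres of the map $p\mapsto(\nu(\psi(p)))_{\psi\in\Psi}$ on $\cA$ are convex, they are permuted by $W$, and each is
a finite union of cells. These fibres and their $G(\cO)$-translates are called blocks. One of the blocks is $\{o\}$.

\begin{lemma}\label{blocks} The blocks form a partition of $\cB$.
\end{lemma}

\proof They cover $\cB=G(\cO)\cA$. Let $C,C'\subset\cA$ be two of the fibres, and assume that $gp\in C'$ for some $p\in C$
and some $g\in G(\cO)$. We have to show that $gC=C'$.\\[1ex]
By (\ref{fixer}), we can write $g=nu$ with $n\in N$ and $u\in U_{\{o,p\}}$. The latter group is generated by the elements
$u_\alpha(c)$ with $v(c)\geq\max(0,-\alpha(p))$. Since $v$ takes integer values, this condition is equivalent to
$$v(c)\geq\max(0,-\nu(\alpha(p))),$$
and so it is the same for all points of $C$. Hence $u$ fixes $C$ pointwise. The element $n$ fixes $o$, so it acts through $W$.
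Therefore $gC=nC$ is a fibre meeting $C'$, and equals $C'$.\hb

\begin{lemma}\label{zero} For every block $C\not=\{o\}$, we have
$$\sum_{\sigma\subset C}(-1)^{\dim\sigma}=0.$$
\end{lemma}

\proof We may assume that $C\subset\cA$ is a fibre. It is locally closed, and the sum is its Euler characteristic in cohomology
with compact support. The set $C$ is defined by equations $\psi=0$ and by inequalities
$$j-1<\pm\psi\leq j\qquad(j\geq 1),$$
and at least one such inequality occurs. Consequently, a ray starting at $o$ either misses $C$, or meets it in a half-open
interval whose end points depend continuously on the ray. Thus $C$ is homeomorphic to $Y\times(0,1]$, where $Y$ is its radial
projection to a sphere. The cohomology with compact support of such a product vanishes.\hb

Next we attach operators on functions to the cells, using filtrations of $V$ of the type introduced in \cite{MP}. Choose a
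lattice $L\subset V$ which is a representation of the split model over $\cO$ (see \cite[I.10.4]{J}). It is the direct sum of
its weight spaces $L_w=L\cap V_w$. For $x_w\in V_w$, let $v(x_w)$ be the supremum of the integers $a$ such that
$x_w\in\varpi^aL_w$. For $p\in\cA$ and $x=\sum_wx_w\in V$, we put
$$v_p(x)=\min_w\,(v(x_w)+w(p)).$$
Then $v_{np}(nx)=v_p(x)$ for $n\in N$. For $x\in L_w$, we have $u_\alpha(c)x=\sum_{j\geq 0}c^jx_j$ with $x_j\in L_{w+j\alpha}$, which
shows that $U_{\{p\}}$ preserves $v_p$. By (\ref{fixer}), the rule $v_{gp}(gx)=v_p(x)$ therefore defines $v_p$ for all $p\in\cB$.\\[1ex]
Fix an integer $r\geq 0$, and consider the lattices
$$A_p=\{x\in V\,:\,v_p(x)\geq-r\}\ \supset\ B_p=\{x\in V\,:\,v_p(x)>r\}.$$
For $p\in\cA$, they are the direct sums of their weight components
\begin{equation}A_{p,w}=\varpi^{-r-\lfloor w(p)\rfloor}L_w,\qquad B_{p,w}=\varpi^{r+1-\lceil w(p)\rceil}L_w.\label{explicit}
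\end{equation}
In particular, they depend only on the cell $\sigma$ containing $p$, and we denote them by $A_\sigma$ and $B_\sigma$. Let
$\cS_\sigma\subset\cS(V)$ be the finite dimensional space of functions which are supported on $A_\sigma$ and invariant under
translation by $B_\sigma$. If $\sigma'$ is a face of $\sigma$, then $A_\sigma\subset A_{\sigma'}$ and $B_{\sigma'}\subset B_\sigma$, and
thus $\cS_\sigma\subset\cS_{\sigma'}$. Any given function in $\cS(V)$ belongs to $\cS_o$ once $r$ is large enough.\\[1ex]
For a locally integrable function $F$ on $V$, we define $E_\sigma F\in\cS_\sigma$ by
$$(E_\sigma F)(x)=\frac{1}{\vol(B_\sigma)}\int_{B_\sigma}F(x+y)\,dy\quad\mbox{ for }x\in A_\sigma,$$
and by zero outside $A_\sigma$. Since $A_{g\sigma}=gA_\sigma$ and $B_{g\sigma}=gB_\sigma$, we have
\begin{equation}(E_{g\sigma}f)|g=E_\sigma(f|g)\quad\mbox{ for all }g\in G,\ f\in\cS(V).\label{equivariance}\end{equation}

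The following observation is the reason for the definition of the blocks.

\begin{proposition}\label{constant} If $f\in\cS_o$, then $E_\sigma f$ depends only on the block containing $\sigma$.
\end{proposition}

\proof The space $\cS_o$ is preserved by $G(\cO)$. By (\ref{equivariance}), it therefore suffices to consider the cells in a fibre
$C\subset\cA$. Let $p\in\sigma\subset C$. The space $\cS_o$ is the tensor product of the spaces of functions on the groups
$A_{o,w}/B_{o,w}$, and $E_\sigma$ is the tensor product of the analogous operators on the spaces $V_w$. We examine a single factor,
using (\ref{explicit}).
\begin{itemize}
\item If $w(p)=0$, the operator acts as the identity.
\item If $w(p)>0$, then $A_{p,w}$ contains both $A_{o,w}$ and $B_{p,w}$. A function supported on $A_{o,w}$ is thus still supported
on $A_{p,w}$ after averaging, and the cut-off has no effect. The operator acts by averaging over
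$B_{p,w}=\varpi^{r+1-\nu(w(p))}L_w$.
\item If $w(p)<0$, then $B_{p,w}\subset B_{o,w}$, and the averaging has no effect. The operator acts by cutting off to
$A_{p,w}=\varpi^{-r-\nu(w(p))}L_w$.
\end{itemize}
In each case, the result depends only on $\nu(w(p))$.\hb

\section{The inversion formula}\label{inversion}

We first translate the weight inequality into a convergence statement. The Haar measure on $V$ is normalized by $\vol(L)=1$.

\begin{lemma}\label{convergence} If $(V,\chi)$ is integrable, then
$$\int_G\int_V|\varphi(x)\,(f|g)(x)|\,dx\,dg<\infty$$
for all $\varphi,f\in\cS(V)$.
\end{lemma}

\proof Both functions are bounded by multiples of the characteristic function of some $\varpi^{-a}L$. After rescaling $x$, it
remains to bound
$$\int_G|\chi(g)|\,\vol(L\cap g^{-1}L)\,dg.$$
The integrand is constant on the double cosets $G(\cO)\lambda(\varpi)^{-1}G(\cO)$ for $\lambda\in X_*(T)$, which cover $G$. On such a
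double coset, it takes the value
$$q^{\theta(\lambda)-\sum_{w\in\Omega}w(\lambda)^+}.$$
The volume of the double coset is at most a constant times $q^{\sum_{\alpha\in\Phi}\alpha(\lambda)^+}$ (see \cite[3.2]{Mac}). The two
sides of (\ref{weights}) are continuous and positively homogeneous in $\lambda$, so they differ by at least
$\varepsilon\|\lambda\|$ for some $\varepsilon>0$. The integral is thus bounded by a multiple of
$\sum_\lambda q^{-\varepsilon\|\lambda\|}$.\hb

From now on, assume that $(V,\chi)$ is integrable. By Fubini's theorem, $Jf$ is then defined almost everywhere and is locally
integrable. Applying this to the characteristic functions of the countably many lattices $\varpi^{-a}L$, we see that the
exceptional set of measure zero can be chosen independently of $f$.\\[1ex]
For the application to Hall algebras, we have to work with slightly more general objects than distributions.

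\begin{definition} A compatible system is a family of linear forms $D_\sigma:\cS_\sigma\rightarrow{\bf C}$, indexed by the cells, such
that
\begin{itemize}
\item $D_\sigma$ is the restriction of $D_{\sigma'}$ whenever $\sigma'$ is a face of $\sigma$,
\item $D_{g\sigma}(f)=D_\sigma(f|g)$ for all $g\in G$ and all $f\in\cS_{g\sigma}$.
\end{itemize}
\end{definition}

The restrictions of a $\chi$-invariant distribution form such a system. Fix a set $\Sigma$ of representatives for the $G$-orbits
of cells, which is finite by Lemma \ref{cells}.

\begin{proposition}\label{localization} For every compatible system and every $f\in\cS_o$, we have
$$D_o(f)=\sum_{\sigma\in\Sigma}\frac{(-1)^{\dim\sigma}}{\vol(G_\sigma)}\,D_\sigma(E_\sigma Jf).$$
\end{proposition}

\proof We evaluate the series
\begin{equation}\sum_{\sigma}(-1)^{\dim\sigma}D_\sigma(E_\sigma f),\label{series}\end{equation}
taken over all cells of $\cB$, in two ways.\\[1ex]
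First we group the cells into $G$-orbits. For $\sigma\in\Sigma$, define $\varphi_\sigma\in\cS_\sigma$ by
$$\varphi_\sigma(x)=\frac{D_\sigma(1_{x+B_\sigma})}{\vol(B_\sigma)}\quad\mbox{ for }x\in A_\sigma.$$
Then $D_\sigma(E_\sigma F)=\int_V\varphi_\sigma(x)F(x)\,dx$ for every locally integrable function $F$. Equivariance of the system and
formula (\ref{equivariance}) give
$$D_{g\sigma}(E_{g\sigma}f)=D_\sigma(E_\sigma(f|g))=\int_V\varphi_\sigma(x)\,(f|g)(x)\,dx.$$
The left hand side depends only on the coset $gG_\sigma$, and the right hand side is absolutely integrable over $G$ by Lemma
\ref{convergence}. Hence the sum over the orbit of $\sigma$ converges absolutely, and Fubini's theorem yields
$$\sum_{g\in G/G_\sigma}D_{g\sigma}(E_{g\sigma}f)=\frac{1}{\vol(G_\sigma)}\int_V\varphi_\sigma(x)\,Jf(x)\,dx
=\frac{D_\sigma(E_\sigma Jf)}{\vol(G_\sigma)}.$$
So the series (\ref{series}) converges absolutely to the right hand side of the claimed formula.\\[1ex]
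By absolute convergence and Lemma \ref{blocks}, we may also group the cells into blocks. Let $C$ be a block. By Proposition
\ref{constant}, the functions $E_\sigma f$ for $\sigma\subset C$ all equal one function $f_C$. If $\sigma,\sigma'\subset C$ and $\sigma'$
is a face of $\sigma$, then $D_\sigma(f_C)=D_{\sigma'}(f_C)$. Since $C$ is a connected finite union of cells, any two of its cells are
joined by a chain of face relations inside $C$. Thus $D_\sigma(E_\sigma f)$ has the same value for all $\sigma\subset C$. By Lemma
\ref{zero}, the block contributes zero unless $C=\{o\}$. The remaining term is $D_o(E_of)=D_o(f)$.\hb

We obtain the following more precise version of Theorem \ref{density}:

\begin{theorem}\label{formula} Assume that $(V,\chi)$ is integrable. Let $f\in\cS(V)$, and choose $r$ so large that $f\in\cS_o$. Then
$$f\equiv\sum_{\sigma\in\Sigma}\frac{(-1)^{\dim\sigma}}{\vol(G_\sigma)}\,E_\sigma Jf\pmod{\cN}.$$
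In particular, $f\in\cN$ if and only if $Jf$ vanishes almost everywhere.
\end{theorem}

\proof By Proposition \ref{localization}, the difference of the two sides is annihilated by every linear form on $\cS(V)/\cN$, so
it belongs to $\cN$. If $Jf$ vanishes almost everywhere, the right hand side is zero, and thus $f\in\cN$. Conversely, invariance of
the Haar measure gives $J(f'|g)=Jf'$ for all $f'\in\cS(V)$ and $g\in G$, so $J$ vanishes on $\cN$.\hb

\example Let $Q$ be the oriented cycle of length two, $d=(1,1)$ and $\chi=1$. Then $G=K^*$ acts on $K^2$ with weights $1$ and $-1$.
The building is a line, and $\Sigma$ consists of a vertex and an edge. Take $r=0$, and apply the invariant distribution
$f\mapsto f(0)$ to the theorem. We find that, for every function $f$ on $k^2=\cO^2/\varpi\cO^2$, the value $f(0)$ equals the
mean of $Jf$ over $\varpi\cO\times\varpi\cO$ minus its mean over $\cO\times\varpi\cO$. For the characteristic function of $\cO^2$,
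we have $Jf(x,y)=v(xy)+1$ on $\cO^2$, and the two means indeed differ by $1$.

\section{Computation of the traces on the Hall algebra}\label{hall}

We return to a quiver $Q$, a dimension vector $d$ and a linear form $\theta$ with $\theta(d)=0$. For the torus of diagonal matrices,
a point of $\cA$ is a family of real numbers $\lambda=(\lambda_{is})$, indexed by $i\in Q_0$ and $1\leq s\leq d_i$, and taken up
to a common additive constant. The roots are the differences $\lambda_{it}-\lambda_{is}$ for $s\not=t$, and each arrow
$i\rightarrow j$ contributes the weights $\lambda_{jt}-\lambda_{is}$. The linear form on $\cA$ attached to $\chi_\theta$ is
$\theta(\lambda)=\sum_{i,s}\theta_i\lambda_{is}$. It is not changed by a unitary twist.

\begin{lemma}\label{criterion} The pair $(R_d(K),\chi_\theta)$ is integrable if and only if (\ref{euler}) holds.
\end{lemma}

\proof For $c\in{\bf R}$, let $e(c)$ be the dimension vector whose $i$-th entry counts the indices $s$ with $\lambda_{is}\leq c$.
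The number $(x-y)^+$ is the measure of the set of all $c$ such that $y\leq c<x$. Moreover, $\theta(d)=0$ implies
$\theta(\lambda)=-\int\theta(e(c))\,dc$. Therefore
$$\theta(\lambda)+\sum_{\alpha\in\Phi}\alpha(\lambda)^+-\sum_{w\in\Omega}w(\lambda)^+
=\int_{\bf R}\big(\langle e(c),d-e(c)\rangle-\theta(e(c))\big)\,dc.$$
The integrand vanishes where $e(c)$ equals $0$ or $d$. If $\lambda\not=0$ in $\cA$, then $0<e(c)<d$ on an interval of positive length.
Thus (\ref{euler}) implies (\ref{weights}). For the converse, use families $\lambda$ with entries $0$ and $1$.\hb

Together with Theorem \ref{density}, the next lemma completes the proof of Theorem \ref{quivers}. The identity in its proof is
the one used by Kac \cite{Ka} to study the fundamental region.

\begin{lemma} In both cases listed in Theorem \ref{quivers}, the form $\theta_0$ satisfies (\ref{euler}).
\end{lemma}

\proof We may assume that $d$ is supported on all of $Q$, and that $\sum_id_i>1$, since otherwise there is nothing to prove. For
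$0<e<d$, put $x_i=e_i/d_i\in[0,1]$. Then
\begin{eqnarray*}
2\big(\langle e,d-e\rangle-\theta_0(e)\big)&=&(e,d-e)\\
&=&\sum_{i\in Q_0}x_i(1-x_i)\,d_i\,(d,i)-\sum_{a:i\rightarrow j}d_id_j(x_i-x_j)^2.
\end{eqnarray*}
If $d$ belongs to the fundamental region, this number is at most zero. If it is zero, then all $x_i$ coincide by connectedness,
and their common value lies strictly between $0$ and $1$. Consequently, $d$ is divisible and $(d,i)=0$ for all $i$, which gives
$\langle d,d\rangle=0$. This settles the second case.\\[1ex]
Now assume that a simple representation exists. Then $Q$ is strongly connected. At each vertex, the incoming maps are jointly
surjective and the outgoing maps are jointly injective. Thus $\langle d,i\rangle\leq 0$ and $\langle i,d\rangle\leq 0$, and $d$ belongs
to the fundamental region. If $(d,i)=0$ for all $i$, then $Q$ is of extended Dynkin type, the single loop included. Being strongly
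connected, it is an oriented cycle. Simplicity then forces all $d_i$ to equal $1$, so $d$ is indivisible.\hb

We turn to lattice counts, and take $\chi=\chi_\theta$. Each $h\in H_d$ is regarded as the function on $R_d(K)$ which vanishes
outside $L=R_d(\cO)$ and evaluates $h$ on the reduction modulo $\varpi$ inside $L$. Write $\cO^d$ for the lattice $(\cO^{d_i})_i$.

\begin{lemma}\label{finite} A simple representation $X\in R_d(K)$ preserves only finitely many lattices up to rescaling. All orbital
integrals converge at $X$, we have $Jh(X)=\tau_X(h)$ for $h\in H_d$, and $\tau_X$ is a $\theta$-trace.
\end{lemma}

\proof Consider the $\cO$-algebra of endomorphisms of $\bigoplus_iK^{d_i}$ generated by the maps of $X$ and the projections to the
summands. By Burnside's theorem, it contains $\varpi^b\,{\rm End}(\bigoplus_i\cO^{d_i})$ for some $b$. A lattice preserved by $X$ can
be rescaled to lie in $\cO^d$ but not in $\varpi\cO^d$, and then it contains $\varpi^b\cO^d$. This proves finiteness.\\[1ex]
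The map $g\mapsto\Lambda=g^{-1}\cO^d$ identifies $G(\cO)\backslash G$ with the set of lattices up to rescaling. We have
$gX\in\varpi^{-a}L$ if and only if the simple representation $\varpi^aX$ preserves $\Lambda$. So the integrand of any orbital integral
at $X$ has compact support. Since $\chi_\theta(g)=|\Lambda|^{-\theta}$, the case $a=0$ gives $Jh(X)=\tau_X(h)$.\\[1ex]
For the last claim, we use the change of lattice from Ribet's lemma \cite{Ri}. Let $\Lambda$ be preserved by $X$, let
$U\subset\Lambda/\varpi\Lambda$ be a subrepresentation of dimension vector $e$, and let $\Lambda'\subset\Lambda$ be its inverse image. Then
$U'=\varpi\Lambda/\varpi\Lambda'$ is a subrepresentation of $\Lambda'/\varpi\Lambda'$ which is isomorphic to $(\Lambda/\varpi\Lambda)/U$ and has
quotient $U$. Moreover,
$$|\Lambda'|^{-\theta}=q^{-\theta(e)}|\Lambda|^{-\theta}.$$
The assignment $(\Lambda,U)\mapsto(\Lambda',U')$ is a bijection between the terms of $\tau_X(h*h')$ and those of $\tau_X(h'*h)$, for
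$h\in H_e$ and $h'\in H_{d-e}$. The claim follows.\hb

We now apply the constructions of section \ref{cancellation} with $r=0$, taking for $\Psi$ the set of all differences of two
distinct coordinates $\lambda_{is}$. The cells then have the following familiar description.\\[1ex]
A point $p\in\cA$ defines a valuation $(c_{is})\mapsto\min(v(c_{is})+p_{is})$ on $\bigoplus_iK^{d_i}$, up to a constant, and $v_p$ is
the corresponding operator valuation. The balls of this valuation form a periodic chain of lattices. In this way, the cells
$\sigma$ of dimension $l$ in $\cB$ correspond to the chains
$$\ldots\supsetneq\Lambda^0\supsetneq\Lambda^1\supsetneq\ldots\supsetneq\Lambda^l\supsetneq\Lambda^{l+1}=\varpi\Lambda^0\supsetneq\ldots,$$
and faces correspond to subchains. A representation belongs to $A_\sigma$ if it preserves each $\Lambda^j$, and to $B_\sigma$ if it maps
each $\Lambda^j$ to $\Lambda^{j+1}$. Hence
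$$A_\sigma/B_\sigma\simeq R_{e^0}(k)\times\ldots\times R_{e^l}(k),$$
where $e^j$ is the dimension vector of $\Lambda^j/\Lambda^{j+1}$. The vertices are the lattices up to rescaling. They form a single
$G$-orbit, and $o=\cO^d$ has stabilizer $G(\cO)$.

\begin{proposition}\label{extension} For every $\theta$-trace $\tau$ on $H_d$, there exists a compatible system such that $D_o$ restricts
to $\tau$ on $H_d\subset\cS_o$.
\end{proposition}

\proof For $f\in\cS_o$, let $D_o(f)$ be the value of $\tau$ on the average of $f$ over $G(\cO)$. For a vertex $\Lambda=g\cO^d$ and
$f\in\cS_\Lambda$, put $D_\Lambda(f)=D_o(f|g)$. This is independent of the choice of $g$. Explicitly, we average $f$ over the stabilizer
of $\Lambda$, regard the result as an element of $H_d$, apply $\tau$, and multiply by $\chi_\theta(g)=|\Lambda|^\theta$.\\[1ex]
It suffices to show that the forms attached to the vertices of a cell $\sigma$ agree on $\cS_\sigma$; their common restriction is then
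the required $D_\sigma$. By periodicity of the chain, we only have to compare $\Lambda^0$ and $\Lambda^1$. Both forms are invariant under
the group of base changes preserving every $\Lambda^j$, and this group surjects onto the product of the base change groups of the
spaces $R_{e^j}(k)$. We may therefore restrict to functions
$$f=h_0\otimes\ldots\otimes h_l,\qquad h_j\in H_{e^j}.$$
Let $M$ be the number of flags of $Q_0$-graded subspaces of $\bigoplus_ik^{d_i}$ with subquotients of dimension vectors
$e^0,\ldots,e^l$. It does not depend on the order of the $e^j$. Put $h=h_l*\ldots*h_1$. By the definition of the Hall product, the
averages of $f$ over the stabilizers of $\Lambda^0$ and of $\Lambda^1$ are $M^{-1}h*h_0$ and $M^{-1}h_0*h$, respectively. Since
$|\Lambda^1|^\theta=q^{-\theta(e^0)}|\Lambda^0|^\theta$, the trace property gives
$$D_{\Lambda^1}(f)=\frac{|\Lambda^0|^\theta}{M}\,q^{-\theta(e^0)}\,\tau(h_0*h)=\frac{|\Lambda^0|^\theta}{M}\,\tau(h*h_0)=D_{\Lambda^0}(f),$$
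as required.\hb

This yields Theorem \ref{traces}:

\begin{theorem} If simple representations of dimension vector $d$ exist and $\theta$ satisfies (\ref{euler}), then their lattice counts
span the space of $\theta$-traces on $H_d$.
\end{theorem}

\proof The lattice counts are $\theta$-traces by Lemma \ref{finite}. Assume that $h\in H_d$ is annihilated by all of them. By the same
lemma, $Jh$ vanishes at all simple representations, and hence almost everywhere. Let $\tau$ be any $\theta$-trace, and extend it to a
compatible system by Proposition \ref{extension}. Lemma \ref{criterion} allows us to apply Proposition \ref{localization}, which gives
$\tau(h)=D_o(h)=0$. Since $H_d$ is finite dimensional, $\tau$ is a linear combination of lattice counts.\hb

\section{Comments}

The Euler characteristic computed in \cite{R} counts primitive necklaces in the arrows. Theorem \ref{traces} leads to a necklace
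count for the same moduli over a local field, with generators of the Hall algebra as beads.\\[1ex]
\example Let $Q$ have one vertex and $m\geq 2$ loops, so that $\theta_0=0$. By a theorem of Sevenhant and Van den Bergh
(\cite{SV}; see \cite{BS} for quivers with loops), the twisted Hall algebra is the positive part of a quantized Borcherds algebra.
Since $(d,e)<0$ for all $d,e>0$, there are no Serre relations and no commutation relations, and this algebra is free. The Euler form is
symmetric, so the twist can be removed by rescaling the graded pieces. Thus $H/[H,H]$ has a basis of cyclic words in the generators.
Let $P(t)=\sum_{n\geq 0}(\dim H_n)t^n$ be the series counting conjugacy classes of $m$-tuples of matrices over $k$. If $c_n$ denotes the
dimension of the span of the lattice counts of all simple $n$-dimensional representations over $K$, we conclude that
$$\sum_{n\geq 1}c_nt^n=\sum_{s\geq 1}\frac{\phi(s)}{s}\log P(t^s),$$
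where $\phi$ is Euler's function.\\[2ex]
The density principle transfers symmetries of the generic orbits to all invariant distributions. For a very small quiver, this
recovers a well-known theorem.\\[1ex]
\example Let $Q$ have two vertices, one arrow in each direction, and a loop at the second vertex, and let $d=(1,n)$. Then
$G={\rm GL}_n(K)$ acts on triples $(A,x,y)$ consisting of a matrix, a column and a row. This is the linear model of the
Jacquet--Rallis trace formula studied in \cite{Z}, and Theorem \ref{quivers} applies for all $n$ and all unitary $\chi$.\\[1ex]
A simple triple is determined up to isomorphism by the characteristic polynomial of $A$ and the numbers $yA^ix$. So the involution
$$s(A,x,y)=(A^t,y^t,x^t)$$
preserves the orbit of every simple triple. It intertwines the actions of $g$ and $(g^t)^{-1}$, and thus $J(f\circ s)=Jf$ at simple
triples for $\chi=1$. It follows that every invariant distribution is fixed by $s$. In characteristic zero, this is the key statement in
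the proof of the multiplicity one theorem for general linear groups in \cite{AGRS}.\\[2ex]
The strict inequality in (\ref{weights}) cannot be replaced by a weak one.\\[1ex]
\example For $G={\rm SL}_2(K)$, $V=K^2\oplus K^2$ and $\chi=1$, the two sides of (\ref{weights}) are equal. The generic orbits are the
non-zero level sets of the determinant. They are closed and have trivial stabilizers, so their orbital integrals converge. The map
$s(x,y)=(y,-x)$ commutes with $G$ and preserves these orbits, so $J(f-f\circ s)$ vanishes almost everywhere for every $f$. However, the
invariant distribution
$$f\mapsto\int_{K^2}f(x,0)\,dx$$
is not fixed by $s$. Hence the density principle fails.\\[2ex]
Equality in (\ref{weights}) also occurs for adjoint representations, and for the divisible isotropic dimension vectors which are excluded
from Theorem \ref{quivers}. Our results therefore do not contain those of \cite{HC} and \cite{X}. For a non-symmetric quiver and the trivial
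character, we have proved density only when $\langle e,d-e\rangle<0$ for all $0<e<d$, and we do not know whether the existence of simple
representations suffices. Finally, Proposition \ref{constant} depends on the existence of compact open subgroups of $V$, so the method
says nothing about the real or the complex numbers.

\end{document}
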